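\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\midp}{mid}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vrad}{vrad}

\title{From Minimal Width to Gromov Width via a Lagrangian Product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex body in $\R^{2n}$ of minimal width $w$ contains a symplectic ball of capacity $w^2/(C\log^{24}(2n))$. No symmetry is assumed. Affine embeddings give only $w^2/n$ in general, and a loss of $\log n$ is unavoidable. It follows that all normalized symplectic capacities agree, up to a polylogarithmic factor, on every convex body whose difference body has bounded cotype $2$ constant. This includes all simplices and all Lagrangian products of two simplices. The proof uses the Lagrangian product of a simplex and a cube to record, in commuting action variables, the directions in which a point fails to lie in the body.
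\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-int}

Gromov's non-squeezing theorem \cite{Gr} bounds from above the size of a ball that embeds symplectically into a given subset of $(\R^{2n},\omega_0)$. Bounds from below require constructions, and in high dimensions few are available, even for convex targets. Let $B^{2n}(a)$ be the open ball of capacity $a$, that is, of radius $\sqrt{a/\pi}$. The \emph{Gromov width} $c_G(K)$ is the supremum of those $a$ for which $B^{2n}(a)$ embeds symplectically into $K$. The \emph{cylindrical capacity} $c_Z(K)$ is the infimum of those $a$ for which $K$ embeds symplectically into $B^2(a)\times\R^{2n-2}$. Every normalized symplectic capacity lies between these two.

Some of the best understood targets are Lagrangian products $A\times_L B$, where $A$ lies in the space of positions and $B$ in the space of momenta. The product $\triangle^n\times_L\Box^n$ of the standard open simplex and the open unit cube contains a symplectic image of $B^{2n}(a)$ for every $a<1$ \cite{Tr,LMS}. Using the Toda lattice, Ostrover, Ramos and Sepe \cite{ORS} showed that a ball also fills the product of a suitable simplex with the Voronoi cell of $A_n$, and they asked which Lagrangian products are balls. Recently it was shown in \cite{OAI} that $c_G(A\times_L A^\circ)=4$ for every centrally symmetric convex body $A$. Hence $c_G=c_Z$ on all centrally symmetric convex Lagrangian products \cite{TZ}. Without symmetry this equality is false, by the counterexample of Haim-Kislev and Ostrover to Viterbo's conjecture \cite{HKO}. Its asymptotic version, which goes back to Hermann, is still open; see \cite[Question 1.3]{GO} and \cite[Problem 8]{CHLS}.

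\begin{ques}\label{ques}
Is there an absolute constant $C$ such that $c_Z(K)\le C\,c_G(K)$ for every convex body $K\subset\R^{2n}$ and every $n$?
\end{ques}

Viterbo \cite{V} proved this inequality with $4n^2$ in place of $C$. Later dimension-free estimates compare $c_Z$ with the volume \cite{AMO} and, for centrally symmetric bodies, with the Ekeland--Hofer--Zehnder capacity $c_{\rm EHZ}$ \cite{GO}. These estimates do not produce balls.

In this paper we answer Question \ref{ques}, up to a power of $\log n$, for a large affinely invariant class of bodies without symmetry. Write $\|\cdot\|_Q$ for the norm with unit ball $Q$. Let $C_2(K)$ be the cotype $2$ constant of the difference body $K-K$. This is the least constant such that
\[
\Big(\sum_i\|v_i\|_{K-K}^2\Big)^{1/2}\le C_2(K)\Big(\E\,\Big\|\sum_i\pm v_i\Big\|_{K-K}^2\Big)^{1/2}
\]
for all finite families of vectors, where the signs are independent and uniform. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

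\begin{thm}\label{thm-cotype}
Every convex body $K\subset\R^{2n}$ satisfies
\[
c_Z(K)\le C\,C_2(K)^3\log^{24}(2n)\;c_G(K).
\]
\end{thm}

\begin{cor}\label{cor-simplex}
All normalized symplectic capacities agree up to a factor $C\log^{24}(2n)$ on every simplex in $\R^{2n}$, and on every Lagrangian product of two simplices.
\end{cor}

\begin{proof}
The difference body of a simplex is linearly equivalent to a hyperplane section of the unit ball of $\ell_1$, so its cotype $2$ constant is at most $\sqrt2$. For a product of two simplices the constant is therefore at most $2$.
\end{proof}

Theorem \ref{thm-cotype} is deduced from an embedding theorem that makes no assumption on the body. Let $\B$ be the closed Euclidean unit ball. The \emph{minimal width} $w(K)$ is the least distance between two parallel hyperplanes enclosing $K$. Equivalently, it is the largest $w$ with $w\B\subset K-K$. By Steinhagen's theorem \cite{St}, $K$ contains a Euclidean ball of radius $c\,w(K)/\sqrt n$, and this order is sharp. Thus $c_G(K)\ge c\,w(K)^2/n$, and we know of no better general bound in the literature. Our main result shows that for symplectic balls the factor $n$ almost disappears.

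\begin{thm}\label{thm-main}
Every convex body $K\subset\R^{2n}$ satisfies
\[
c_G(K)\ \ge\ \frac{w(K)^2}{C\log^{24}(2n)}.
\]
\end{thm}

This is sharp up to the exponent of the logarithm: by Proposition \ref{prop-sharp}, the number $24$ cannot be replaced by any number smaller than $1$.

\begin{proof}[{\bf Proof of Theorem \ref{thm-cotype}}]
Let $h$ be the support function of $K-K$, and let $\beta$ be the maximum of $\omega_0(u,v)$ over all $u,v$ with $h(u),h(v)\le1$. A translate of $K$ lies in $K-K$, and $K-K$ lies in the set $\{|\langle u,\cdot\rangle|\le1,\ |\langle v,\cdot\rangle|\le1\}$ for a maximizing pair $u,v$. This set is a symplectic cylinder over a parallelogram of area $4/\beta$. Hence $c_Z(K)\le4/\beta$, as in \cite[Theorem 1.6]{GO}.

Pisier's factorization theorem \cite[Theorem 4.1]{Pi1} states the following. If $T\colon E\to F$ is an operator between finite-dimensional normed spaces, and $E^*$ and $F$ have cotype $2$ constants at most $C_2$, then $T$ factors through a Hilbert space with product of norms at most $C\,C_2^3\|T\|$. Regard $\omega_0$ as an operator of norm $\beta$ from $(\R^{2n},h)$ to its dual, whose unit ball is $K-K$. With $\gamma=C\,C_2(K)^3\beta$, we obtain linear maps $T_1,T_2$ into a Hilbert space such that
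\[
\omega_0(u,v)=\langle T_1u,T_2v\rangle,\qquad |T_iu|^2\le\gamma\,h(u)^2 .
\]
The quadratic form $q(u)=(|T_1u|^2+|T_2u|^2)/(2\gamma)$ satisfies
\[
q\le h^2,\qquad|\omega_0(u,v)|\le2\gamma\sqrt{q(u)q(v)}.
\]
By Williamson's theorem, after a linear symplectic change of coordinates we have $q(u)=\sum_j a_j^2|u_j|^2$ on $\C^n$. The second inequality gives $a_j^2\ge1/(2\gamma)$ for all $j$. The first then gives $w(K)^2\ge1/(2\gamma)$ in the new coordinates, and Theorem \ref{thm-main} completes the proof.
\end{proof}

We now describe the proof of Theorem \ref{thm-main}. A body of width $2$ contains a translate of every diameter of $\B$, but the translation depends on the diameter. We would therefore like to translate each point of a ball by a vector that depends on the point. Such a map can be made symplectic if the vector depends only on Poisson commuting functions of other coordinates.

To produce these functions, we split $\C^n$ into about $\log n$ blocks and use a small part of each block to measure the preceding one. That part is a copy of $\triangle^d\times_L\Box^d$. Its simplex coordinates store the outcome, while the bound on its cube coordinates limits the disturbance caused by the measurement. Few coordinates suffice because, for a suitable center, the directions in which $K$ is thin form a set of small metric entropy. Finally, the outcomes are copied into a single block, from which they can be read with almost no disturbance. This allows us to translate the measuring coordinates themselves.

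Several ingredients are borrowed. The measuring Hamiltonian has the form of von Neumann's model of a quantum measurement. The encoding of the outcome combines hyperplane hashing \cite{Ch} with a Bloom filter \cite{Bl}. The choice of the center follows Rudelson's iteration over subspaces \cite{Ru}. Storing information in a translation of another factor is an idea from symplectic folding, in particular from Guth's construction \cite{Gu}.

We do not settle Question \ref{ques} in general. Theorem \ref{thm-main} transfers to $K$ only the \emph{linear} symplectic balls in $K-K$, and for some rotated cubes these are much smaller than the Gromov width \cite[Theorem 1.8]{GO}. We have not tried to optimize the exponent $24$, and we expect that the example of Proposition \ref{prop-sharp} has the correct order.

\begin{conj}
Every convex body $K\subset\R^{2n}$ satisfies $c_G(K)\ge c\,w(K)^2/\log(2n)$.
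\end{conj}

\noindent{\bf Structure of the paper:}
Section \ref{sec-examples} contains examples, including the one that makes a logarithm necessary. In Section \ref{sec-tools} we choose the center and construct the measurement. Theorem \ref{thm-main} is proved in Section \ref{sec-proof}.

\section{Some examples}\label{sec-examples}

\subsection{Lagrangian products and other bodies}

\begin{cor}
For any two convex bodies $A,B\subset\R^n$,
\[
c_G(A\times_LB)\ge\frac{w(A)\,w(B)}{C\log^{24}(2n)}.
\]
\end{cor}

\begin{proof}
After the symplectic rescaling $(A,B)\mapsto(sA,s^{-1}B)$ with a suitable $s$, both factors have minimal width $\sqrt{w(A)w(B)}$, and so does their product.
\end{proof}

The constant $C_2(K)$ is an affine invariant. It is bounded, and so Theorem \ref{thm-cotype} gives polylogarithmic equivalence of all capacities, for every even-dimensional affine image of the following bodies:
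\begin{itemize}
\item a body of constant width, whose difference body is a Euclidean ball;
\item the corner $\{x: x_i\ge0,\ \sum x_i^p\le1\}$ with $1\le p\le2$, whose difference body is within a factor $2$ of the unit ball of $\ell_p$;
\item the set of positive semidefinite Hermitian matrices of trace one, since the trace norm has cotype $2$ \cite{TJ}.
\end{itemize}

The corner $K=\{x\in\B: x_i\ge0\}\subset\R^{2n}$ shows that affine embeddings cannot prove these results. It has minimal width $1$. If an ellipsoid in $K$ has center $z$, then by Hadamard's inequality the product of its semi-axes is at most $\prod z_i\le(2n)^{-n}$. So an affine symplectic ball in $K$ has capacity at most $\pi/(2n)$.

\subsection{A logarithmic loss is necessary}

The next example is a symplectic form of the logarithmic growth of the triangular projection of matrices \cite{KP}.

\begin{prop}\label{prop-sharp}
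For every $n$ there is a simplex $K\subset\R^{2n}$ with $w(K)\ge1$ and $c_G(K)\le C/\log(2n)$.
\end{prop}

\begin{proof}
For $j=1,\dots,2n$ let $e_j=n^{-1/2}\big(e^{\pi\mathrm i(2k-1)j/2n}\big)_{k=1}^n\in\C^n$. Summing a geometric series shows that these vectors form a real orthonormal basis. It also shows that, for $0<s<2n$,
\[
\omega_0(e_j,e_{j+s})=0\ \ (s\text{ even}),\qquad
\omega_0(e_j,e_{j+s})=\frac1{n\sin(\pi s/2n)}\ge\frac2{\pi s}\ \ (s\text{ odd}).
\]
Put $e=(2n)^{-1/2}\sum_je_j$ and $K=\{x:\langle x,e_j\rangle\ge0\text{ for all }j,\ \langle x,e\rangle\le1\}$. This simplex contains the part of $\B$ in an orthant, so $w(K)\ge1$.

For a polytope with outer unit normals $u_i$ and support numbers $h_i$, \cite[Theorem 1.1]{HK} states that $1/(2c_{\rm EHZ})$ is the maximum of $\sum_{i<j}\beta_i\beta_j\omega_0(u_i,u_j)$. The maximum is taken over all orderings of the facets and all $\beta_i\ge0$ with $\sum\beta_iu_i=0$ and $\sum\beta_ih_i=1$. Give the normals $-e_1,\dots,-e_{2n}$ the weight $(2n)^{-1/2}$, and give the last normal $e$ the weight $1$. The terms involving $e$ cancel, so
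\[
\frac1{2c_G(K)}\ge\frac1{2c_{\rm EHZ}(K)}\ge\frac1{2n}\sum_{i<j}\omega_0(e_i,e_j)\ge\sum_{\substack{s\le n\\ s\text{ odd}}}\frac1{\pi s}\ge c\log(2n).\qedhere
\]
\end{proof}

\section{Measuring with a Lagrangian product}\label{sec-tools}

For a subspace $V$ we write $\B_V$ for its unit ball, $P_V$ for the orthogonal projection onto it, and $g_V$ for a standard Gaussian vector in it. The support function of a set $Q$ is $h_Q$, and $\vrad(Q)$ is the radius of a ball with the same volume as $Q$. For an origin-symmetric convex body $Q\subset V$ put
\[
\ell(Q)=\E\|g_V\|_Q .
\]
A contraction is an average of orthogonal maps, so
\begin{equation}\label{eq-contr}
\E\|Tg_V\|_Q\le\|T\|\,\ell(Q)\quad\text{for every linear }T\colon V\to V.
\end{equation}
In particular, $\ell$ does not increase on passing to a section. Taking one-dimensional sections gives
\begin{equation}\label{eq-inrad}
\B_V\subset2\ell(Q)\,Q .
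\end{equation}
We use Kirszbraun's extension theorem, Gaussian concentration, and the following three standard results (see \cite{Pi2}), in which $k=\dim V$.
\begin{itemize}
\item \emph{Sudakov's inequality.} If $\mathcal N\subset V$ is finite and $\tau$-separated, then $\tau\sqrt{\log|\mathcal N|}\le C\,\E\max_{u\in\mathcal N}\langle g_V,u\rangle$.
\item \emph{Urysohn's inequality.} $\vrad(Q)\le C\ell(Q^\circ)/\sqrt k$.
\item \emph{The $MM^*$-estimate.} Every origin-symmetric convex body has an invertible linear image $Q$ with $\ell(Q)\,\ell(Q^\circ)\le Ck\log(2k)$.
\end{itemize}

\subsection{Two consequences of large width}

Let $K\subset\R^N$ be a convex body with $K-K\supset2\B$. Then there is a Borel map $\midp\colon\R^N\to\R^N$ such that
\begin{equation}\label{eq-mid}
\midp(y)\pm y\in|y|\,K\quad\text{for all }y .
\end{equation}

\begin{lem}\label{lem-cover}
Suppose also that $0\in K$. For every orthogonal projection $\Pi$ of rank at most $k$ there is a vector $m_\Pi$ with $m_\Pi+\Pi\B\subset2\sqrt k\,K$.
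\end{lem}

\begin{proof}
Let $g$ be a standard Gaussian vector and put $m_\Pi=\sqrt{\pi/2}\;\E\midp(\Pi g)$. For a unit vector $v$, \eqref{eq-mid} and convexity give
\[
m_\Pi+\Pi v=\sqrt{\pi/2}\;\E\big[\midp(\Pi g)+\operatorname{sign}\langle v,g\rangle\,\Pi g\big]\in\sqrt{\pi/2}\;\E|\Pi g|\,K\subset2\sqrt k\,K.
\]
By convexity, the same inclusion holds for all $v\in\B$.
\end{proof}

The next proposition says that, seen from a suitable center, $K$ has radius at least $c\log^{-4}(2N)$ in most directions. For bodies in isotropic position, estimates of this kind were proved in \cite{BK,Bi}. Here the Euclidean structure is prescribed, and we argue directly.

\begin{prop}\label{prop-center}
There is a point $z$ in the interior of $K$ such that
\[
\ell\big((K-z)\cap(z-K)\big)\le C\sqrt N\log^4(2N).
\]
\end{prop}

\begin{proof}
Fix a subspace $F$ of dimension $k\ge1$. We first find a large symmetric section of $K$ parallel to $F$. Let $r$ be the power of $2$ with $N/k\le r<2N/k$, and put $s=2r\sqrt k$. Let $g_1,\dots,g_r$ be independent copies of $g_F$, and set
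\[
m=\sum_i\midp(g_i)\Big/\sum_i|g_i|\ \in K.
\]
With probability at least $1/2$ we have $\sum|g_i|\le s$. In that case \eqref{eq-mid} gives $m+s^{-1}\sum\pm g_i\in K$ for every choice of signs.

For fixed $m$, the points $z\in K$ with $2z-m\in K$ form the set $(m+K)/2$, which has relative volume $2^{-N}$. By Fubini's theorem there is a point $z_F\in K$ such that, with probability at least $2^{-N-1}$, both $\sum|g_i|\le s$ and $2z_F-m\in K$. On this event, all the vectors $(2s)^{-1}\sum\pm g_i$ belong to
\[
S_F=\{y\in F: z_F\pm y\in K\}.
\]
Take the signs from the rows of an $r\times r$ Hadamard matrix. The resulting $r$ vectors $r^{-1/2}\sum\pm g_i$ are independent copies of $g_F$. On the above event they all lie in $4\sqrt{rk}\,S_F\subset6\sqrt N S_F$. Therefore
\[
\mathbb P\big(g_F\in6\sqrt N S_F\big)\ge2^{-(N+1)/r}\ge4^{-k}.
\]
Since $\mathbb P(|g_F|>4\sqrt k)\le e^{-9k/2}$, the body $S=6\sqrt NS_F\cap4\sqrt k\,\B_F$ has Gaussian measure at least $8^{-k}$. Hence $\vrad(S)\ge c\sqrt k$.

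By the $MM^*$-estimate and Urysohn's inequality, there is $T\in\mathrm{GL}(F)$ with $\ell(T^{-1}S)=1$ and $\vrad(T^{-1}S)\le C\sqrt k\log(2k)$. Since $S\subset4\sqrt k\,\B_F$, we also have $\E|Tg_F|\le4\sqrt k$. Thus the singular values $\sigma_1\ge\dots\ge\sigma_k$ of $T$ satisfy
\[
\prod_i\sigma_i\ge\big(c/\log(2k)\big)^k,\qquad\sum_i\sigma_i^2\le Ck .
\]
Let $j=\lceil k/2\rceil$. We have $\prod_{i<j}\sigma_i\le\exp(\sum\sigma_i^2)\le C^k$ and $k-j+1\ge k/2$, so $\sigma_j\ge c/\log^2(2k)$. Consequently $\|T^{-1}P_{F'}\|\le C\log^2(2k)$ for some $j$-dimensional subspace $F'\subset F$. By \eqref{eq-contr} applied to $T^{-1}S$,
\[
\E\|g_{F'}\|_{S_F}\le C\sqrt N\log^2(2N).
\]

Start with $F_1=\R^N$, and let $F_{i+1}$ be the orthogonal complement of $F_i'$ in $F_i$. This gives $\R^N=F_1'\oplus\dots\oplus F_t'$ with $t\le C\log(2N)$. Let $z$ be the average of the points $z_{F_i}$. Then $(K-z)\cap(z-K)$ contains $t^{-1}S_{F_i}$ for each $i$. By the triangle inequality, its $\ell$-value is at most $t\sum_i\E\|g_{F_i'}\|_{S_{F_i}}\le C\sqrt N\log^4(2N)$.
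\end{proof}

\subsection{The measurement}

From now on $n$ is larger than a suitable absolute constant, and
\[
\lambda=\log n,\qquad p=\lceil104\lambda\rceil,\qquad\tau=10^{-6}/p .
\]
We label the points of a net by small sets of indices. Nearby points will have nearly the same label, while the labels of many distant points will have a large union.

\begin{lem}\label{lem-hash}
Let $\mathcal N$ be a $\tau$-separated subset of a Euclidean unit ball with $|\mathcal N|\le e^k$, where $k\ge1$. Let $2\le N\le n^2$ be an integer. There are an integer $b\le Ck$ and sets $I(u)\subset\{1,\dots,Nb\}$, $u\in\mathcal N$, such that:
\begin{enumerate}[label=(\alph*)]
\item $|I(u)|\le2b$;
\item the symmetric difference of $I(u)$ and $I(u')$ has at most $4bp|u-u'|$ elements;
\item $|I(u_1)\cup\dots\cup I(u_N)|\ge Nb/4$ whenever $u_1,\dots,u_N$ are $\frac14$-separated.
\end{enumerate}
\end{lem}

\begin{proof}
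For each index $i$, independently, do the following. Choose $p$ standard Gaussian linear functionals in one more dimension, and mark each of the $2^p$ sign patterns independently with probability $1/N$. Put $i\in I(u)$ if the sign pattern of the vector $(u,1)$ is marked.

The angle between $(u,1)$ and $(u',1)$ lies between $|u-u'|/2$ and $|u-u'|$. One functional separates these vectors with probability equal to this angle divided by $\pi$. So the cardinalities in (a) and (b) are binomial random variables with means $b$ and at most $bp|u-u'|$, respectively. Note that $p|u-u'|\ge10^{-6}$ for $u\neq u'$. By Chernoff's bound, each instance of (a) or (b) fails with probability at most $e^{-cb}$.

Two points at distance at least $1/4$ have the same sign pattern with probability at most $(1-1/26)^p\le N^{-2}$. Hence the points in (c) have distinct patterns with probability at least $1/2$. A given index therefore belongs to the union with probability at least $(1-1/e)/2>0.3$, and each instance of (c) fails with probability at most $e^{-cNb}$.

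There are at most $e^k$, $e^{2k}$ and $e^{Nk}$ instances of (a), (b) and (c). So $b=\lceil Ck\rceil$ works for a large absolute constant $C$.
\end{proof}

On $\C^d$ we use the actions $\theta=\mu(a)=(\pi|a_1|^2,\dots,\pi|a_d|^2)$. When $a_i\notin[0,\infty)$, we also use the angle $\eta_i=\arg(a_i)/2\pi\in(0,1)$. These coordinates identify
\[
\Omega_d=\{a\in\C^d:\ \pi|a|^2<1,\ a_i\notin[0,\infty)\text{ for all }i\}
\]
symplectically with $\triangle^d\times_L\Box^d$. We fix signs so that the flow of a Hamiltonian $G$ satisfies $\dot\theta_i=\partial G/\partial\eta_i$.

\begin{prop}\label{prop-measure}
Let $K\subset\C^n$ be a convex body with $0\in K$ and $K-K\supset2\B$. Let $V\subset\C^n$ be a complex subspace, and let $Q\subset V$ be an origin-symmetric convex body with $1/2\le\ell(Q)\le\sqrt n$. Then there are an integer $d\le C\lambda^7\ell(Q)^2$, a symplectic embedding
\[
\Phi\colon\operatorname{int}\B_V\times\Omega_d\to V\times\C^d,\qquad(x,a)\mapsto(x',a'),
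\]
and a smooth map $m\colon\R^d\to C\lambda^2K$ with all first partial derivatives in $C\lambda d\,(K-K)$, such that
\[
|x'|\le2,\qquad\pi|a'|^2\le\pi|a|^2+1,\qquad x'+m(\mu(a'))\in4Q+C\lambda^2K .
\]
\end{prop}

\begin{proof}
Put $\delta_j=2^{-j}$, and let $J\ge1$ be the least positive integer with $\delta_J\le1/(2\ell(Q))$. Then $J\le\lambda$, and $\delta_J\B_V\subset Q$ by \eqref{eq-inrad}. Moreover, $\delta_j\ell(Q)\ge1/2$ for $j<J$. Put $\alpha_j=(1+1/J)^j$, so that $1\le\alpha_j\le3$ for $0\le j\le J$.

The map $\Phi$ is a composition of $J$ steps, numbered $j=0,\dots,J-1$. Step $j$ uses its own group of $d_j$ coordinates of $\C^d$, with actions $\theta^j$ and angles $\eta^j$. It will have the following properties. It leaves the later groups and the earlier actions unchanged. It moves $x$ by at most $\tau\delta_j$. It increases the sum of the actions by at most $4\tau^2\delta_j^2$. In particular, we always have $|x|\le2$ and $\|\theta\|_1\le2$, and the first two conclusions follow.

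Step $j$ also produces a smooth family of linear maps $W_j(\theta^j)\colon V\to V$. We set
\[
\mathcal P_j(\theta)=Q+\sum_{i<j}W_i(\theta^i)\B_V ,
\]
and we show by induction that just before step $j$ the current point satisfies
\begin{equation}\label{eq-ind}
\dist\big(x,\alpha_j\mathcal P_j(\theta)\big)\le\delta_j .
\end{equation}
This is clear for $j=0$. Assume it for some $j<J$, and write $\delta=\delta_j$.

\smallskip\noindent\emph{The residual.}
For arbitrary $x$ and $\theta$, let $\bar x$ be the point of $\alpha_{j+1}\mathcal P_j(\theta)$ nearest to $x$, and put $r(x,\theta)=(x-\bar x)/\delta$. This map is continuous and $\delta^{-1}$-Lipschitz in $x$. It depends on $\theta$ only through $\theta^0,\dots,\theta^{j-1}$. At a point satisfying \eqref{eq-ind} we have $|r|\le1$ and
\[
\alpha_{j+1}h_{\mathcal P_j}(r)=\langle r,\bar x\rangle\le\langle r,x\rangle\le\alpha_jh_{\mathcal P_j}(r)+\delta .
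\]
Since $\alpha_{j+1}-\alpha_j\ge1/J$ and $Q\subset\mathcal P_j$, it follows that $r\in\B_V\cap J\delta\,Q^\circ$.

Let $\mathcal N$ be a maximal $\tau$-separated subset of $\B_V\cap J\delta\,Q^\circ$. By Sudakov's inequality, $|\mathcal N|\le e^k$ with $k=C(J\delta\ell(Q)/\tau)^2\ge1$. Put
\[
\kappa=\tau^2\delta^2,\qquad N=\lceil200/\kappa\rceil\le C\lambda^2n\le n^2,
\]
and apply Lemma \ref{lem-hash}. We take
\[
d_j=Nb\le C\tau^{-4}J^2\ell(Q)^2\le C\lambda^6\ell(Q)^2 .
\]
The scale $\delta$ has cancelled, so $d=\sum_jd_j\le C\lambda^7\ell(Q)^2$.

\smallskip\noindent\emph{The flow.}
For $u\in\mathcal N$ let $\phi(u)=b^{-1/2}\mathbf 1_{I(u)}\in\R^{d_j}$. By Lemma \ref{lem-hash}(a) and (b),
\[
|\phi(u)|\le2,\qquad|\phi(u)-\phi(u')|^2\le\frac{4p}{\tau}|u-u'|^2=\frac{|u-u'|^2}{(500\tau)^2}.
\]
Extend $\phi$ to a $(500\tau)^{-1}$-Lipschitz map from $V$ to the ball of radius $2$ in $\R^{d_j}$. The vector $f(x,\theta)$ with components $\phi_i(r(x,\theta))^2$ satisfies
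\begin{equation}\label{eq-f}
f_i\ge0,\qquad\|f\|_1\le4,\qquad\|f(x,\theta)-f(y,\theta)\|_1\le\frac{|x-y|}{\tau\delta},
\end{equation}
where the last bound follows from the Cauchy--Schwarz inequality. Let $\tilde f$ be a mollification of $f$ in the variables $(x,\theta^0,\dots,\theta^{j-1})$. We take the scale so small that, near points with $|x|\le2$ and $\|\theta\|_1\le2$, the map $r$ varies by at most $\tau$ on the support of the mollifier. The bounds \eqref{eq-f} hold for $\tilde f$ as well.

Step $j$ is the time-one map of the Hamiltonian
\[
G=\kappa\sum_{i=1}^{d_j}\eta^j_i\,\tilde f_i(x,\theta^0,\dots,\theta^{j-1}).
\]
It is smooth on the open set where no coordinate of the $j$-th group lies in $[0,\infty)$. Along its flow, $\eta^j$ and $\theta^0,\dots,\theta^{j-1}$ are constant, so the coordinates of the earlier groups are only rotated. Since $0<\eta_i^j<1$, \eqref{eq-f} gives
\[
\dot\theta^j=\kappa\tilde f\ge0,\qquad|\dot x|\le\kappa/(\tau\delta)=\tau\delta .
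\]
The actions do not decrease, so the flow stays in this open set and exists for all positive times. Its time-one map is therefore a symplectic embedding with the properties announced above.

Consider a trajectory starting at a point $(x,\theta)$ that satisfies \eqref{eq-ind}. Choose $u\in\mathcal N$ with $|r(x,\theta)-u|\le\tau$. The increment of $\theta^j_i$ equals $\kappa$ times the mean of $\phi_i^2$ with respect to a probability measure. This measure does not depend on $i$ and is supported within distance $3\tau$ of $u$. Let $\bar\phi$ be the mean of $\phi$ for the same measure. Then $|\bar\phi-\phi(u)|\le3/500$, and after the step $\theta_i^j\ge\kappa\bar\phi_i^2$. At most $4b(3/500)^2<b/8$ indices $i\in I(u)$ can have $\bar\phi_i<1/(2\sqrt b)$. Hence, after the step,
\begin{equation}\label{eq-lit}
\theta^j_i\ge\frac{\kappa}{4b}\quad\text{for all but at most $b/8$ indices }i\in I(u).
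\end{equation}

\smallskip\noindent\emph{Reading the outcome.}
Say that $\vartheta\in\R^{d_j}$ \emph{selects} a point $v\in\mathcal N$ if $\vartheta_i\ge\kappa/(8b)$ for all but at most $b/8$ indices $i\in I(v)$. Suppose that $\vartheta$ selects $N$ points that are $\frac14$-separated. By Lemma \ref{lem-hash}(c), at least $Nb/4-Nb/8$ of its coordinates are then at least $\kappa/(8b)$. So $\|\vartheta\|_1\ge\kappa N/64>3$.

If $\|\vartheta\|_1\le3$, choose a maximal $\frac14$-separated set of selected points, by a rule that depends only on which points are selected. Let $\Pi(\vartheta)$ be the orthogonal projection onto its real span. This projection has rank less than $N$, and $|\Pi(\vartheta)v-v|\le1/4$ for every selected point $v$. If $\|\vartheta\|_1>3$, put $\Pi(\vartheta)=0$.

Let $\chi$ be a smooth probability density supported in $[-1/d_j,1/d_j]^{d_j}$ with $\|\partial_i\chi\|_{L^1}\le Cd_j$. With $m_\Pi$ as in Lemma \ref{lem-cover}, define
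\[
W_j=\delta\,(\chi*\Pi),\qquad m_j=\delta\,(\chi*m_\Pi).
\]
Since $\delta\sqrt N\le C\lambda$, that lemma and convexity give
\begin{equation}\label{eq-mj}
m_j(\vartheta)+W_j(\vartheta)\B_V\subset C\lambda K,\qquad\partial_im_j(\vartheta)\in C\lambda d_j(K-K).
\end{equation}

Return to the trajectory above, and let $\theta^j$ denote the actions after the step. We have $\|\theta^j\|_1\le2$ and $1/d_j\le\kappa/(8b)$. So by \eqref{eq-lit}, every $\vartheta\in\theta^j+[-1/d_j,1/d_j]^{d_j}$ selects $u$ and has $\|\vartheta\|_1\le3$. Therefore $|W_j(\theta^j)u-\delta u|\le\delta/4$. The new value of $x$ is within $2\tau\delta$ of $\bar x+\delta u$, where $\bar x$ refers to the starting point. It is thus within $\delta/2$ of
\[
\bar x+W_j(\theta^j)u\in\alpha_{j+1}\mathcal P_{j+1}(\theta).
\]
This proves \eqref{eq-ind} for $j+1$.

After the last step we have $x'\in3\mathcal P_J(\theta)+Q=4Q+3\sum_jW_j(\theta^j)\B_V$. By \eqref{eq-mj}, the map $m(\theta)=3\sum_jm_j(\theta^j)$ has the required properties.
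\end{proof}

\section{The proof of the main result}\label{sec-proof}

For bounded $n$, Theorem \ref{thm-main} follows from Steinhagen's theorem. So we continue to assume that $n$ is large. By scaling, we may assume that $w(K)=4$. We will construct a symplectic embedding of $\Omega_n$ into $C\lambda^{12}K$, after an affine symplectic change of $K$.

\subsection{Coordinates and blocks}

Let $\mathcal E$ be the John ellipsoid of $K-K$. Let $\mathcal F$ be the ellipsoid with $h_{\mathcal F}(u)^2=(h_{\mathcal E}(u)^2+16|u|^2)/8$. Then
\[
\B\subset\mathcal F,\qquad2\mathcal F\subset K-K\subset4\sqrt n\,\mathcal F .
\]
After a linear symplectic map, $\mathcal F=\{\sum_j|z_j|^2/a_j^2\le1\}$ with $a_1\le\dots\le a_n$. Linear non-squeezing gives $a_1\ge1$. Since the $a_j$ may be arbitrarily large, we distinguish two cases.
\begin{enumerate}[label=Case \Alph*:,leftmargin=*]
\item $a_{\lceil n/2\rceil}\le n^{10}$. Put $\Lambda=n^{10}$, and let $s$ be the number of $j$ with $a_j\le\Lambda$.
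\item $a_{\lceil n/2\rceil}>n^{10}$. Put $\Lambda=a_{\lceil n/2\rceil}$ and $s=\lceil n/2\rceil$.
\end{enumerate}
In both cases $s\ge n/2$. Let $S=\C^s$ be the span of the first $s$ coordinate planes. In each of the remaining planes apply the symplectic map $(x_j,y_j)\mapsto(\Lambda x_j/a_j,a_jy_j/\Lambda)$. The semi-axes of $\mathcal F$ in $S$ now lie in $[1,\Lambda]$. For $j>s$, the semi-axis along $x_j$ equals $\Lambda$ and the one along $y_j$ is at least $\Lambda$. In particular, $K-K\supset2\B$ in the new coordinates.

Apply Proposition \ref{prop-center} to $K$, using the Euclidean structure whose unit ball is $\mathcal F$. Move the resulting center to the origin, and put $K_0=K\cap(-K)$. By \eqref{eq-contr} and \eqref{eq-inrad}, in the standard Euclidean structure we have
\begin{equation}\label{eq-K0}
\ell(K_0)\le C\lambda^4\sqrt n,\qquad n^{-1}\B\subset n^{-1}\mathcal F\subset K_0\subset K\subset K-K\subset n\mathcal F .
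\end{equation}

Next, split $S$ into mutually orthogonal complex subspaces $V_0,\dots,V_t$ of complex dimensions $\nu_0,\dots,\nu_t$. Each $\nu_l$ is half of the dimension not yet used, rounded up. Then $t+1\le2\lambda$ and $\nu_0\ge n/4$. If $\nu_l\ge2$, then $l<t$ and $\nu_{l+1}\ge\nu_l/4$.

The unitary group of $S$ acts transitively on its unit sphere. So for a Haar-random unitary map $U$ of $S$,
\[
\E_U\,\ell(K_0\cap UV_l)=\frac{\E|g_{V_l}|}{\E|g_S|}\,\ell(K_0\cap S)\le C\lambda^4\sqrt{\nu_l}.
\]
Divide by $\sqrt{\nu_l}$ and sum over $l$. This shows that the splitting can be chosen with $\ell(K_0\cap V_l)\le C\lambda^5\sqrt{\nu_l}$ for all $l$. We choose unitary coordinates on $S$ adapted to it, and we put
\[
Q_l=\lambda^{11}K_0\cap V_l,\qquad\text{so that}\quad\ell(Q_l)\le C\lambda^{-6}\sqrt{\nu_l}.
\]

Call $l$ \emph{active} if $\ell(Q_l)\ge1/2$. If $l$ is not active, then $\B_{V_l}\subset Q_l$ by \eqref{eq-inrad}. If $l$ is active, then $\nu_l\ge2$, and Proposition \ref{prop-measure} provides $D_l$, $\Phi_l$ and $M_l$ in the roles of $d$, $\Phi$ and $m$. Since
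\[
D_l\le C\lambda^{-5}\nu_l\le\nu_{l+1},
\]
we may identify $\C^{D_l}$ with the span of the first $D_l$ coordinate planes of $V_{l+1}$.

Below, sums over $l$ that involve $D_l$, $M_l$ or $\theta_l$ run over the active indices. Put $D=\sum_lD_l\le Cn/\lambda^5$. For $\theta=(\theta_l)\in\R^D$ put $M(\theta)=\sum_lM_l(\theta_l)$. Finally, let
\[
X=V_1\oplus\dots\oplus V_t,\qquad Y=V_0\oplus S^\perp .
\]
Let $Z\subset Y$ be the span of the real coordinate axes of $V_0$ in Case A, and of $S^\perp$ in Case B. In both cases $Z$ is isotropic and $\dim Z\ge n/4$. By \eqref{eq-K0}, the projections of $K-K$ to $X$ and to $Z$ lie in $n\Lambda\B$. Since $\Lambda\ge n^{10}$, the bounds of Proposition \ref{prop-measure} give
\begin{equation}\label{eq-M}
P_XM\text{ and }P_ZM\text{ are bounded by }\Lambda^2\text{ and are }\Lambda^2\text{-Lipschitz}.
\end{equation}

\subsection{Storing the outcomes}

Because $D$ is much smaller than $\dim Z$, a translation along $Z$ can store $\theta$ with high precision.

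\begin{lem}\label{lem-code}
There are smooth maps $\psi_l\colon\R^{D_l}\to Z\cap\lambda^5K_0$ such that the map $F(\theta)=P_ZM(\theta)+\sum_l\psi_l(\theta_l)$ satisfies
\[
|F(\theta)-F(\theta')|>10\quad\text{whenever }\theta,\theta'\in[0,2]^D\text{ and }|\theta-\theta'|\ge\Lambda^{-6}.
\]
\end{lem}

\begin{proof}
Let $\mathcal C=Z\cap\lambda^5K_0$. Consider the grids $\Gamma_l=[0,2]^{D_l}\cap\Lambda^{-12}\Z^{D_l}$ and their product $\Gamma$, which has at most $\Lambda^{13D}$ points. Let $\sigma=C_0/\sqrt n$ in Case A, where $C_0$ is a large absolute constant, and let $\sigma=\Lambda^{1/2}$ in Case B. Let $\xi_l\colon\Gamma_l\to Z$ be independent centered Gaussian fields with independent coordinates, each of covariance
\[
\sigma^2\exp\big(-\Lambda^{14}|\theta_l-\theta_l'|^2\big).
\]
Put $F_0(\theta)=P_ZM(\theta)+\sum_l\xi_l(\theta_l)$. We claim that, with positive probability, the following hold at all grid points:
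\begin{enumerate}[label=(\roman*)]
\item $|F_0(\theta)-F_0(\theta')|\ge30$ if $|\theta-\theta'|\ge\Lambda^{-6}/2$;
\item $|\xi_l(\theta_l)-\xi_l(\theta_l')|\le\Lambda^{10}|\theta_l-\theta_l'|$;
\item $\dist(\xi_l(\theta_l),\mathcal C)\le1/(2\lambda)$.
\end{enumerate}

In (i), some $l$ has $|\theta_l-\theta'_l|\ge\Lambda^{-7}$. So $F_0(\theta)-F_0(\theta')$ is a Gaussian vector with covariance at least $\sigma^2\mathrm{Id}$. Bounding its density shows that it lies in $30\B_Z$ with probability at most $(C/(\sigma\sqrt n))^{\dim Z}$. This is at most $e^{-n/4}$ in Case A, by the choice of $C_0$, and at most $\Lambda^{-n/10}$ in Case B.

An instance of (ii) fails with probability at most $\mathbb P(|g_Z|\ge\Lambda^2)\le e^{-\Lambda}$.

For (iii) in Case A, \eqref{eq-K0} and Markov's inequality give $\mathbb P(\sigma g_Z\in\mathcal C)\ge1/2$. By Gaussian concentration, an instance fails with probability at most $e^{-cn/\lambda^2}$. In Case B we have $\mathcal C\supset(\Lambda/n)\B_Z$, so the failure probability is at most $\mathbb P(|g_Z|\ge\Lambda^{2/5})\le\Lambda^{-n/10}$.

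There are at most $6\lambda\Lambda^{26D}$ instances in all. In Case A this number is at most $e^{Cn/\lambda^4}$, and each instance fails with probability at most $e^{-cn/\lambda^2}$. In Case B each instance fails with probability at most $\Lambda^{-n/10}$, while $D\le Cn/\lambda^5$. The claim follows.

Fix such fields. Compose $\xi_l$ with the nearest point projection onto $\mathcal C$, and extend the result to a $\Lambda^{10}$-Lipschitz map $\R^{D_l}\to\mathcal C$. Mollify at scale $\Lambda^{-12}$ to obtain $\psi_l$. Then $|F-F_0|\le2$ on $\Gamma$, and $F$ is $n\Lambda^{10}$-Lipschitz. Every point of $[0,2]^D$ is within $\sqrt n\,\Lambda^{-12}$ of a grid point, at which the value of $F$ differs by at most $1$. So (i) gives the lemma.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}

For a vector $v$, let $H_v$ be the linear Hamiltonian whose time-one map is the translation by $v$. It depends linearly on $v$, and $|H_v(z)|\le|v||z|$.

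\begin{proof}[{\bf Proof of Theorem \ref{thm-main}}]
Write a point of $\Omega_n$ as $(z_0,\dots,z_t,z_\infty)$, with $z_l\in V_l$ and $z_\infty\in S^\perp$. For each active $l$, in increasing order, we apply two maps.

First we apply $\Phi_l$ to the $V_l$-component and the first $D_l$ coordinates of $V_{l+1}$. Let us check that this is defined. These $D_l$ coordinates have not yet been changed, so they form a point of $\Omega_{D_l}$. The quantity $\pi|z_l|^2$ was initially less than $1$ and has increased by at most $1$, so $|z_l|<1$. Denote by $\theta_l\in[0,2]^{D_l}$ the actions of the $D_l$ coordinates after $\Phi_l$ has been applied.

Second, we apply the time-one map of the Hamiltonian
\[
H_{v_l(\mu(a))}(y),\qquad v_l=\psi_l+P_YM_l,
\]
where $y\in Y$ and $a\in\C^{D_l}\subset X$. Its flow preserves $\mu(a)$. Thus it translates $y$ by $v_l(\theta_l)$, rotates the coordinates of $a$, and changes nothing else.

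The composition of all these maps is a symplectic embedding of $\Omega_n$. For active $l$, let $z_l'$ be the $V_l$-component just after $\Phi_l$ has been applied. For inactive $l\ge1$, let $z_l'$ be the final $V_l$-component, and if $0$ is inactive, let $z_0'=z_0$. Then $|z_l'|\le2$ for all $l$. The image point $(x,y)\in X\oplus Y$ is
\[
x=z_1'+\dots+z_t',\qquad y=z_0'+z_\infty+P_YM(\theta)+\sum_l\psi_l(\theta_l).
\]
For active $l$ we have $z_l'+M_l(\theta_l)\in4Q_l+C\lambda^2K$. For inactive $l$ we have $z_l'\in\B_{V_l}\subset Q_l$. Also $z_\infty\in\Lambda^{-1}\mathcal F\subset K_0$ and $\psi_l(\theta_l)\in\lambda^5K_0$. Adding these inclusions, we get
\begin{equation}\label{eq-almost}
\big(x+P_XM(\theta),\,y\big)\in C\lambda^{12}K .
\end{equation}
Since $Z$ lies in $V_0$ or in $S^\perp$, we also have
\begin{equation}\label{eq-read}
|P_Zy-F(\theta)|\le2 .
\end{equation}

It remains to carry out the translation of $x$ by $P_XM(\theta)$. For $\zeta\in Z$ choose, in a Borel manner, a point $\hat\theta(\zeta)\in[0,2]^D$ that minimizes $|F(\cdot)-\zeta|$. If $|\zeta-F(\theta)|\le3$, then $|F(\hat\theta(\zeta))-F(\theta)|\le6$. In that case Lemma \ref{lem-code} and \eqref{eq-M} give
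\[
|P_XM(\hat\theta(\zeta))-P_XM(\theta)|\le\Lambda^{-4}.
\]
Let $\widehat M\colon Z\to X$ be the convolution of $P_XM\circ\hat\theta$ with a smooth probability density $\chi$ supported in $\B_Z$, chosen so that $\|\nabla\chi\|_{L^1}\le Cn$. By \eqref{eq-read}, at every point of the image we have
\begin{equation}\label{eq-slow}
|\widehat M(P_Zy)-P_XM(\theta)|\le\Lambda^{-4},\qquad\|d\widehat M(P_Zy)\|\le Cn\Lambda^{-4}.
\end{equation}

Now apply the time-one map of the Hamiltonian $H_{\widehat M(P_Zy)}(x)$ on $X\oplus Y$. Since $Z$ is isotropic, the components of $P_Zy$ Poisson commute, so they are constant along the flow. Hence the flow is complete, and it translates $x$ by $\widehat M(P_Zy)$. By \eqref{eq-M} and \eqref{eq-slow}, on the image of $\Omega_n$ it moves $y$ by at most
\[
Cn\Lambda^{-4}\big(|x|+\Lambda^2\big)\le\Lambda^{-1}.
\]
The resulting point is therefore within $2/\Lambda$ of the point in \eqref{eq-almost}. Since $n^{-1}\B\subset K$, it lies in $C\lambda^{12}K$.

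We have embedded $\Omega_n\cong\triangle^n\times_L\Box^n$ symplectically into $C\lambda^{12}K$. This Lagrangian product contains a symplectic image of $B^{2n}(a)$ for every $a<1$ \cite{Tr,LMS}. Hence $c_G(K)\ge1/(C\lambda^{24})$. The original body had minimal width $4$, so the theorem follows.
\end{proof}

\end{document}
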